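\documentclass{amsart}

\usepackage{latexsym,amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\numberwithin{equation}{section}

\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\cN}{{\mathcal N}}

\title{Symmetries, rationality, and boundary regularity for holomorphic maps between balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f:\B^n\to\B^N$ be holomorphic, with Hermitian invariant group $\Gamma_f\subseteq\Aut(\B^n)$.
If $\Gamma_f$ is not discrete, we show that $f$ continues analytically across a dense open subset of the sphere.
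If in addition $f$ is proper and $n\ge 2$, then $f$ is rational. No boundary regularity is assumed.
For $n\ge2$, we also show that a proper map with $\Gamma_f$ noncompact and modulus of continuity $o(\sqrt t)$
is spherically equivalent to a linear map. Both results are sharp: we construct non-rational proper maps
with $\Gamma_f$ infinite and discrete and with modulus of continuity $O(\sqrt t)$.
The same construction yields, for every finite $\ell$, non-rational proper maps of class $C^\ell$ on the closed ball.

\medskip

\noindent
{\bf AMS Classification Numbers}: 32H35, 32H40, 32H02, 32M05, 32A40.
\end{abstract}

\section{Introduction}

Let $\B^n$ be the unit ball of $\C^n$, and let $f:\B^n\to\B^N$ be holomorphic.
D'Angelo and Xiao ([DX1], [DX2]) attached to $f$ the group $A_f$ of pairs
$(\gamma,\psi)\in\Aut(\B^n)\times\Aut(\B^N)$ satisfying $f\circ\gamma=\psi\circ f$.
Its image in $\Aut(\B^n)$ is the {\bf Hermitian invariant group} $\Gamma_f$.
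This paper concerns how large $\Gamma_f$ can be when $f$ is not rational.
Two maps are {\bf spherically equivalent} if they differ by automorphisms of the source and target.
We call $f$ {\bf totally geodesic} if it is spherically equivalent to $z\mapsto z\oplus0$.

The main theorem of [DX2] assumes that $f(0)=0$ and that $\Gamma_f$ contains a one-parameter group
$e^{itL}$ of unitary maps. If $L$ has $k$ positive eigenvalues, it concludes that $f$ is a polynomial on a
$k$-dimensional subspace. Rationality of $f$ itself follows when $L$ is definite.
For proper maps we remove the conditions on the eigenvalues and on the type of the one-parameter group.

\begin{corollary}\label{c:one}
Let $n\ge2$. A proper holomorphic map $f:\B^n\to\B^N$ for which $\Gamma_f$ contains a nontrivial
one-parameter group is rational.
\end{corollary}

This statement is contained in our main theorem, proved in Section 3.

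\begin{theorem}\label{t:main}
Let $f:\B^n\to\B^N$ be holomorphic, and suppose that $\Gamma_f$ is not discrete.
Then $f$ extends holomorphically across each point of the sphere outside a nowhere dense real algebraic subset.
If $f$ is proper and $n\ge2$, then $f$ is rational.
\end{theorem}

\begin{corollary}\label{c:tri}
Let $n\ge 2$ and let $f:\B^n\to\B^N$ be a proper holomorphic map. Exactly one of the following holds.
\begin{itemize}
\item $f$ is totally geodesic, and $\Gamma_f=\Aut(\B^n)$.
\item $f$ is rational but not totally geodesic, and $\Gamma_f$ is compact.
\item $f$ is not rational, and $\Gamma_f$ is discrete.
\end{itemize}
\end{corollary}

By comparison, [DX2] shows that $\Gamma_f$ is finite or noncompact when $f$ is minimal and is non-rational on
{\it every} affine line. For maps that are not proper, Proposition \ref{p:cone} replaces the subspace
in [DX2] by a cone that contains it and is optimal. See [DX1] and [GL] for the compact groups of rational maps.

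We turn to noncompact groups. A proper map with $\Gamma_f$ noncompact is known to be totally geodesic if it is
rational [DX1], or, by a theorem of Gevorgyan, Wang, and Zimmer [GWZ], if it is $C^2$ on the closed ball.
Huang, Park, Skenderi, Srimurthy, Wen, and Zimmer [HPSSWZ] lowered the regularity to H\"older continuity with exponent
$\alpha>\frac12$, at the cost of assuming that $\Gamma_f$ is Zariski dense.
For $n\ge2$ the next result, proved in Section 4, contains both of these theorems.

\begin{theorem}\label{t:holder}
Let $n\ge2$ and let $f:\B^n\to\B^N$ be a proper holomorphic map whose modulus of continuity is $o(\sqrt t)$ as $t\to0$.
If $\Gamma_f$ is noncompact, then $f$ is totally geodesic.
\end{theorem}

One cannot replace ``not discrete'' by ``infinite'' in Theorem \ref{t:main}, nor $o(\sqrt t)$ by $O(\sqrt t)$ in
Theorem \ref{t:holder}. Put $\Sigma=\B^n\cap\{z_n=0\}$. Call a group $\Gamma\subseteq\Aut(\B^n)$ {\bf admissible} if it is infinite,
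preserves $\Sigma$, and has a subgroup of finite index whose non-identity elements move all points of $\Sigma$
by at least a fixed positive hyperbolic distance. Each loxodromic automorphism generates a conjugate of an admissible group.
By Selberg's lemma, each discrete group that preserves $\Sigma$ and acts cocompactly on it is admissible.

\begin{theorem}\label{t:discrete}
Let $n\ge2$, let $\Gamma\subseteq\Aut(\B^n)$ be admissible, and let $\ell$ be a positive integer.
There are an $N$ and a non-rational proper holomorphic map $f:\B^n\to\B^N$ such that $\Gamma_f$ is discrete and contains $\Gamma$.
The map is H\"older continuous with exponent $\frac12$ on $\overline{\B^n}$, and is of class $C^\ell$ on
$\overline{\B^n}\setminus\partial\Sigma$.
\end{theorem}

The other known route to rationality is boundary smoothness. Forstneri\v c [F1] showed that $N-n+1$ continuous derivatives suffice.
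Huang [Hu] showed that two suffice when $N<2n-1$. These results raise the question whether some number of derivatives,
independent of the codimension, always suffices. Non-rational examples continuous on the closed ball are due to
L\o w [Lw], Forstneri\v c [F2], and Dor [Do], and H\"older continuous ones to Stens\o nes [St].
Our construction answers the question in the negative.

\begin{theorem}\label{t:smooth}
For each $n\ge2$ and each positive integer $\ell$ there are an $N$ and a non-rational proper holomorphic map
$f:\B^n\to\B^N$ of class $C^\ell$ on $\overline{\B^n}$.
\end{theorem}

Section 5 contains the construction, and Section 6 derives Theorems \ref{t:discrete} and \ref{t:smooth} from it.
The target dimensions are very large, and we do not try to minimize them.

\section{Preliminaries}

We write $\langle z,w\rangle$ and $\|z\|$ for the Euclidean inner product and norm in every dimension.
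Automorphisms of a ball are projective transformations. They therefore send complex lines to complex lines.
They are isometries of the metric
\begin{equation}\label{e:metric}
|v|_z^2=\frac{\|v\|^2}{1-\|z\|^2}+\frac{|\langle v,z\rangle|^2}{(1-\|z\|^2)^2}.
\end{equation}
We use two results from the literature. In both, $f:\B^n\to\B^N$ is proper and holomorphic, and $n\ge2$.

\begin{theorem}[{[F1], Theorem 1.4}]\label{t:F}
If $N>n$ and $f$ is of class $C^{N-n+1}$ up to the sphere near one boundary point, then $f$ is rational.
\end{theorem}

After adding a zero component if necessary, we see that $f$ is rational whenever it extends holomorphically across one point of the sphere.

\begin{theorem}[{[DX1], Corollary 3.2}]\label{t:DX}
If $f$ is rational and $\Gamma_f$ is noncompact, then $f$ is totally geodesic.
\end{theorem}

The following lemma is a variant of Proposition 2.3 of [DX2].

\begin{lemma}\label{l:lift}
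Let $f:\B^n\to\B^N$ be holomorphic. Then $\Gamma_f$ is closed, and each one-parameter subgroup $\gamma_t$ of $\Gamma_f$ lifts to a
one-parameter subgroup $(\gamma_t,\psi_t)$ of $A_f$.
\end{lemma}

\begin{proof}
The group $A_f$ is closed, and hence is a Lie group. Its elements satisfy $\psi(f(0))=f(\gamma(0))$.
Since $\Aut(\B^N)$ acts properly on $\B^N$, the projection $A_f\to\Aut(\B^n)$ is a proper map.
Thus $\Gamma_f$ is closed, and $A_f\to\Gamma_f$ is a surjective homomorphism of Lie groups. It is therefore surjective on Lie algebras.
\end{proof}

\section{Continuous symmetries}

We prove Theorem \ref{t:main} by giving the group parameter complex values.
Continuation along complexified orbits is a classical idea; see [BM] for circle actions and [He] for compact groups.
The point here is that it applies to every one-parameter group, and that it always reaches past the sphere somewhere.

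\begin{proposition}\label{p:ext}
Let $f:\B^n\to\B^N$ be holomorphic, and let $\gamma_t$ be a one-parameter subgroup of $\Gamma_f$ with generator
$X(z)=\frac{d}{dt}\gamma_t(z)|_{t=0}$. If $\|p\|=1$ and $\langle X(p),p\rangle\ne0$, then $f$ extends holomorphically to a neighborhood of $p$.
\end{proposition}

\begin{proof}
Choose $\psi_t$ by Lemma \ref{l:lift}. Both $\gamma_t$ and $\psi_t$ are given by matrix exponentials.
They are therefore defined for all $t\in\C$, as automorphisms of ${\mathbb P}^n$ and ${\mathbb P}^N$ depending holomorphically on $t$.

Since $X$ is tangent to the sphere, $\langle X(p),p\rangle$ is purely imaginary. Replacing $t$ by $-t$ if necessary, we have
$$\frac{d}{d\tau}\|\gamma_{i\tau}(p)\|^2\Big|_{\tau=0}=2\,{\rm Re}\,\langle iX(p),p\rangle<0 .$$
Hence there are $\tau_0>0$ and a neighborhood $U$ of $p$ such that $\|\gamma_{i\tau}(z)\|$ decreases on $[0,\tau_0]$ for each $z\in U$.
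After shrinking $U$ we also have $\gamma_{i\tau_0}(U)\subseteq\B^n$.

Fix $z\in U\cap\B^n$. The open set $\{t\in\C:\gamma_t(z)\in\B^n\}$ contains the real axis and the segment from $0$ to $i\tau_0$.
On this set $f(\gamma_t(z))$ and $\psi_t(f(z))$ are holomorphic maps to ${\mathbb P}^N$. They agree for real $t$, and hence at $t=i\tau_0$.
Thus the holomorphic map
$$\psi_{-i\tau_0}\circ f\circ\gamma_{i\tau_0}:U\to{\mathbb P}^N$$
equals $f$ on $U\cap\B^n$. Its value at $p$ lies in $\overline{\B^N}$ by continuity, so near $p$ it takes values in $\C^N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A closed non-discrete subgroup contains a one-parameter group with generator $X\ne0$.
We have $X(z)=a+Bz-\langle z,a\rangle z$ with $a\in\C^n$ and $B$ skew-Hermitian. On the sphere,
$$\langle X(p),p\rangle=2i\,{\rm Im}\,\langle a,p\rangle+\langle Bp,p\rangle .$$
The first term is odd in $p$ and the second is even. If their sum vanished on the sphere, we would have $a=0$ and $B=0$.
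Its zero set is therefore a proper real algebraic subset of the sphere, and is nowhere dense.
Proposition \ref{p:ext} gives the first statement, and Theorem \ref{t:F} gives the second.
\end{proof}

Corollary \ref{c:one} is immediate, and Corollary \ref{c:tri} follows with the help of Theorem \ref{t:DX}.
Properness is needed for rationality, as bounded functions of $z_1z_2$ show ([DX2], Example 4.1). So is the hypothesis $n\ge2$.

\begin{example}
Map the upper half plane into $\{(Z,W)\in\C^2:{\rm Im}\,W>|Z|^2\}$ by $Z=2^{-1/4}w^{1/4}$ and $W=e^{i\pi/4}w^{1/2}$. For $w=|w|e^{i\theta}$,
$${\rm Im}\,W-|Z|^2=|w|^{1/2}\left(\sin\left(\tfrac\theta2+\tfrac\pi4\right)-\sin\tfrac\pi4\right).$$
This map is proper, non-rational, and equivariant under the dilations $w\mapsto e^tw$.
Cayley transforms turn it into a map from $\B^1$ to $\B^2$.
\end{example}

For unitary symmetries of an arbitrary holomorphic map, Hilbert's finiteness argument gives an optimal polynomial conclusion.
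For a compact group $K\subseteq{\bf U}(n)$, the {\bf null cone} ${\mathcal C}_K$ is the common zero set of the
$K$-invariant homogeneous holomorphic polynomials of positive degree.

\begin{proposition}\label{p:cone}
Let $f:\B^n\to\B^N$ be holomorphic with $f(0)=0$ and $K\subseteq\Gamma_f$. Then $f$ agrees with a polynomial on ${\mathcal C}_K\cap\B^n$.
Conversely, if $z_0\notin{\mathcal C}_K$, then some such $f$ is not a polynomial on the line $\C z_0$.
\end{proposition}

\begin{proof}
If $\gamma\in K$ and $(\gamma,\psi)\in A_f$, then $\psi$ fixes $0$ and so is unitary.
We may thus replace $\C^N$ by the span of the image of $f$.
Then $f\circ\gamma=\rho(\gamma)f$ for a continuous unitary representation $\rho$ of $K$, and each homogeneous part $f_d$ satisfies the same identity.
The $\C[z]$-module generated by all the $f_d$ is generated by those with $d\le d_0$, for some $d_0$.
For $d>d_0$ write $f_d=\sum_{j\le d_0}a_jf_j$ with $a_j$ homogeneous of degree $d-j$.
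Averaging over $K$ makes the $a_j$ invariant, so $f_d$ vanishes on ${\mathcal C}_K$.

For the converse, take an invariant homogeneous $P$ of positive degree with $P(z_0)\ne0$, and let $f$ be a small multiple of $e^P-1$.
\end{proof}

Suppose that $e^{itL}\in K$ for real $t$. An invariant polynomial is then invariant under $e^{itL}$ for complex $t$.
Letting $t\to i\infty$ shows that ${\mathcal C}_K$ contains the sum of the positive eigenspaces of $L$.
Hence Proposition \ref{p:cone} includes Theorem 1.1 of [DX2].

\section{Noncompact groups and H\"older continuity}

It was observed in [HPSSWZ] that an exponent greater than $\frac12$ forces $f$ to send the complex axis of a loxodromic symmetry into a line.
We show, with a weaker hypothesis, that $f$ sends every line through a limit point into a line.
As in [GWZ], we use the symmetries to transport a boundary estimate into the interior.

\begin{proof}[Proof of Theorem \ref{t:holder}]
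The map $f$ extends continuously to the closed ball. A target automorphism does not affect the hypotheses, so we assume $f(0)=0$.
The Cauchy estimates give
\begin{equation}\label{e:little}
(1-\|y\|^2)^{1/2}\,\|df_y\|\to0\quad\text{as }\|y\|\to1 .
\end{equation}
For $z\in\B^n$, $a\in\overline{\B^n}\setminus\{z\}$, and $b\in\overline{\B^N}\setminus\{f(z)\}$, use the metrics \eqref{e:metric} to define
$$\sigma(z,a,b)=\frac{1}{|z-a|_z}\ \min_{c\in\C}\big|df_z(z-a)-c\,(f(z)-b)\big|_{f(z)} .$$
This function is continuous. It depends on $a$ and $b$ only through the complex lines joining them to $z$ and $f(z)$. Hence
\begin{equation}\label{e:inv}
\sigma(\gamma(z),\gamma(a),\psi(b))=\sigma(z,a,b)\quad\text{for }(\gamma,\psi)\in A_f .
\end{equation}
To estimate $\sigma(y,0,0)$, choose $c$ so that $df_y(y)-cf(y)$ is orthogonal to $f(y)$. Since $\|f(y)\|\le\|y\|$ by the Schwarz lemma,
\begin{equation}\label{e:sigma}
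\sigma(y,0,0)\le\frac{(1-\|y\|^2)\,\|df_y\|}{(1-\|f(y)\|^2)^{1/2}}\le(1-\|y\|^2)^{1/2}\,\|df_y\| .
\end{equation}

Choose $(\gamma_k,\psi_k)\in A_f$ such that $a_k=\gamma_k^{-1}(0)$ converges to a point $\xi$ of the sphere.
Then $b_k=\psi_k^{-1}(0)=f(a_k)$ converges to $\eta=f(\xi)$, and $\|\eta\|=1$.
For each $z\in\B^n$ we have $\|\gamma_k(z)\|\to1$. By \eqref{e:little}, \eqref{e:inv}, and \eqref{e:sigma},
$$\sigma(z,\xi,\eta)=\lim_k\sigma(z,a_k,b_k)=\lim_k\sigma(\gamma_k(z),0,0)=0 .$$
Thus $df_z(z-\xi)$ is a multiple of $f(z)-\eta$ for every $z$.

Apply Cayley transforms sending $\xi$ and $\eta$ to infinity. Each ball becomes a Siegel domain $\{(\zeta,w):{\rm Im}\,w>\|\zeta\|^2\}$,
and the lines through $\xi$ or $\eta$ become the lines on which $\zeta$ is constant. In these coordinates $f$ therefore has the form
$$f(\zeta,w)=(F(\zeta),G(\zeta,w)),$$
where $G$ is scalar and $F$ is entire. Since $f$ is not constant, there is a point of the sphere at which $f\ne\eta$.
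It corresponds to a finite boundary point $(\zeta_0,w_0)$. Near this point $G$ is continuous up to the boundary, where ${\rm Im}\,G=\|F\|^2$.

For $\zeta$ near $\zeta_0$, the function $\tau\mapsto G(\zeta,\tau+i\|\zeta\|^2)-i\|F(\zeta)\|^2$ is holomorphic and uniformly bounded
on the upper half of a fixed disk about ${\rm Re}\,w_0$, and it is real on the diameter.
By Schwarz reflection there is an $\epsilon>0$ such that, for all $\zeta$ near $\zeta_0$, the function $G(\zeta,\cdot)$ extends to
$|w-w_0|<3\epsilon$ with a uniform bound. Expand
$$G(\zeta,w)=\sum_jc_j(\zeta)(w-w_0-i\epsilon)^j .$$
The $c_j$ are holomorphic near $\zeta_0$, because $(\zeta_0,w_0+i\epsilon)$ is an interior point, and $|c_j|\le C(2\epsilon)^{-j}$.
Hence the series converges uniformly near $(\zeta_0,w_0)$, and $f$ extends holomorphically across a point of the sphere.
It is rational by Theorem \ref{t:F}, and totally geodesic by Theorem \ref{t:DX}.
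\end{proof}

\section{Invariant maps of finite smoothness}

We treat two quadrics at once. Fix $n\ge2$ and $\kappa=\pm1$. For $x=(x_1,x'')\in\C\times\C^{n-1}$ put
$$[x,y]=x_1\overline{y_1}+\kappa\langle x'',y''\rangle,\qquad M=\{x:[x,x]=1\}.$$
The linear group ${\bf U}_\kappa$ preserving this form is transitive on $M$. For $\lambda\ge1$ it also preserves the neighborhood
$$\Omega_\lambda=\Big\{x:\kappa([x,x]-1)<\frac1{4\lambda}\Big\}$$
of $M$. When $\kappa=1$, the quadric $M$ is the sphere. When $\kappa=-1$, it will be identified with the sphere minus $\partial\Sigma$.

\begin{definition}
A subgroup $\Gamma\subseteq{\bf U}_\kappa$ is {\bf uniformly free} if there is a $c>0$ such that $|1-[\gamma p,p]|\ge c$
for all $p\in M$ and all $\gamma\in\Gamma$ other than the identity.
\end{definition}

The goal of this section is the following result.

\begin{theorem}\label{t:constr}
Given $n\ge2$ and a positive integer $s$, there are $\Lambda\ge2$ and $N$ with the following property.
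Let $\Gamma\subseteq{\bf U}_\kappa$ be uniformly free, and let $b$ be a $\Gamma$-invariant holomorphic function on $\Omega_1$ with $|b|^2\le1/\Lambda$.
Then there are constants $C_0$ and $\lambda_0\ge1$, and $\Gamma$-invariant holomorphic maps $g_k:\Omega_{\lambda_k}\to\C^N$ for $k\ge1$,
where $\lambda_k=\Lambda^k\lambda_0$, such that
$$\|g_k\|\le C_0\Lambda^{-sk}\ \text{ on }\Omega_{\lambda_k},\qquad |b|^2+\Big\|\sum_{k\ge1}g_k\Big\|^2=1\ \text{ on }M .$$
If $\kappa=-1$, then also $g_k(tp)\to0$ as $t\to+\infty$, for each $p\in M$.
\end{theorem}

The method of adding peak functions in mutually orthogonal directions is due to L\o w [Lw] and Forstneri\v c [F2].
The iteration is modeled on those of Nash [Na] and K\"all\'en [K] for isometric embeddings.
We gain derivatives by working with jets of high order.
Each new term is made orthogonal to a Taylor polynomial of the current map, rather than only to its value.
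Each also cancels a Taylor polynomial of the current error, which is absorbed into a positive definite Hermitian form and hence into a squared norm.
Compare [CD] for this last device in the polynomial setting.

Throughout, $m$ is a positive integer, to be chosen in terms of $n$ and $s$, and $A=2m+2n+1$.
The letter $C$ denotes constants depending {\it only on $n$ and $m$}.

Fix a scale $\lambda\ge1$. For $x,y\in\C^n$ and $p,q\in M$ put
$$W(x,y)=1+\lambda|1-[x,y]|,\qquad d(p,q)=(\lambda|1-[p,q]|)^{1/2},$$
$$\chi_p(x)=1+\kappa\lambda(1-[x,p]),\qquad \varphi_p=\chi_p^{-A}.$$
Choose $T\in{\bf U}_\kappa$ with $Te_1=p$, and define affine coordinates centered at $p$ by
$$u_p(Tx)=\big(\lambda(x_1-1),\sqrt\lambda\,x''\big).$$
Another choice of $T$ changes $u_p$ by a unitary map. In fact
\begin{equation}\label{e:uu}
\langle u_p(x),u_p(y)\rangle=\lambda^2([x,p]-1)([p,y]-1)+\kappa\lambda\big([x,y]-[x,p][p,y]\big).
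\end{equation}
Let $P_\lambda(p)=\{x:\|u_p(x)\|<\frac1{10}\}$ and $B(p,r)=\{q\in M:d(p,q)\le r\}$.
On $M$ write $x_1=e^{i\theta}(1-\kappa\|x''\|^2)^{1/2}$, with $|\theta|\le\pi$, and let $d\mu=\lambda^n\,d\theta\,dV(x'')$.
This measure is a multiple of the quotient of Lebesgue measure on $\C^n$ by $d[x,x]$, so it is ${\bf U}_\kappa$-invariant.

\begin{lemma}\label{l:geom}
Let $o,p,q\in M$, $x\in\Omega_\lambda$, and $y\in\C^n$.
\begin{enumerate}
\item[(a)] $\|u_p(x)\|\le2W(x,p)$ and $\frac14W(x,p)\le|\chi_p(x)|\le W(x,p)$. Also $P_\lambda(p)\subseteq\Omega_\lambda$.
\item[(b)] $\lambda|[y,x]-[p,x]|\le2\|u_p(y)\|\,W(x,p)$. Consequently $W(x,y)\le5W(x,p)W(y,p)$ if $y\in\Omega_\lambda$, and
\begin{equation}\label{e:comp}
\tfrac12W(x,p)\le W(x,y)\le2W(x,p)\quad\text{if }\|u_p(y)\|\le\tfrac14 .
\end{equation}
\item[(c)] If $x=to$ with $t\ge0$, then $W(o,p)\le2W(x,p)$. Every $x\in\Omega_\lambda$ has this form.
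\item[(d)] If $p,q\in B(o,r)$ and $r\le1$, then $\|u_o(p)\|\le2r$ and $d(p,q)\le3r$.
\item[(e)] $\mu\{W(\cdot,p)\le t\}\le Ct^{2n-1}$ for $t\ge1$, and $\mu(B(p,r))\ge r^{2n}/C$ for $r\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), (b), and (e) we may take $p=e_1$. Write $W=W(x,p)$. The definition of $\Omega_\lambda$ gives
$\|x''\|^2<\frac1{4\lambda}+\kappa(1-|x_1|^2)$. Therefore
$$\lambda\|x''\|^2\le\tfrac14+2\lambda|1-x_1|+\lambda|1-x_1|^2\le W^2,$$
which bounds $u_p(x)$. The same inequality gives $\kappa(|x_1|-1)<\frac1{4\lambda}$.
Hence $|\chi_p(x)|=\lambda|1+\frac\kappa\lambda-x_1|>\frac34$, and $W\le2+|\chi_p(x)|\le4|\chi_p(x)|$.
For $y\in P_\lambda(p)$ we have $\lambda|[y,y]-1|\le\frac2{10}+\frac2{100}<\frac14$. This proves (a).

For (b), write $[y,x]-[p,x]=(y_1-1)\overline{x_1}+\kappa\langle y'',x''\rangle$ and use $|x_1|\le W$ and $\sqrt\lambda\|x''\|\le W$.
The two consequences follow from the triangle inequality and (a).

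In (c), if $\kappa(t-1)>0$, then $\|u_o(x)\|=\lambda|t-1|<\frac14$ and \eqref{e:comp} applies.
Otherwise put $\zeta=[o,p]$. Both $\kappa(t-1)$ and $\kappa(|\zeta|-1)$ are nonpositive, so $|1-t|\,|\zeta|\le|1-t\zeta|$.
Hence $|1-\zeta|\le2|1-t\zeta|$.

For (d) take $o=e_1$. Then $\lambda|1-p_1|\le r^2$ and $\lambda\|p''\|^2=\lambda|1-|p_1|^2|\le3r^2$, and likewise for $q$.
Thus $\|u_o(p)\|^2\le4r^2$ and $\lambda|1-[p,q]|\le6r^2$.

Finally, for $x\in M$, the inequality $W(x,e_1)\le t$ forces $\|x''\|\le t/\sqrt\lambda$ and $|\theta|\le\pi t/\lambda$.
The inequality $|\theta|+\|x''\|^2\le r^2/\lambda$ implies $d(x,e_1)\le r$. These two facts give (e).
\end{proof}

We next discretize $M$. Let $0<r\le\frac1{10}$ and $R\ge10$. Assume that $\lambda$ is so large that
\begin{equation}\label{e:free}
W(\gamma p,p)>R\quad\text{for all }p\in M\text{ and all non-identity }\gamma\in\Gamma .
\end{equation}
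Let $\cN$ be maximal among the $\Gamma$-invariant subsets of $M$ whose distinct points satisfy $d(p,q)>r$.
By \eqref{e:free} and maximality, the sets $B(p,r)$ with $p\in\cN$ cover $M$.
By (d), the sets $B(p,r/3)$ are disjoint, and \eqref{e:comp} holds for $y\in B(p,r)$. Hence (e) gives
\begin{equation}\label{e:count}
\#\{p\in\cN:W(o,p)\le t\}\le Cr^{-2n}t^{2n-1}\qquad(o\in M,\ t\ge1).
\end{equation}
Choose representatives $p_1,p_2,\dots$ of the $\Gamma$-orbits in $\cN$, and put
$$Q_{\gamma p_j}=B(\gamma p_j,r)\setminus\bigcup_{i<j}\Gamma B(p_i,r),\qquad w_p=\mu(Q_p).$$
By (d) and \eqref{e:free} the $Q_p$ partition $M$. We have $w_{\gamma p}=w_p\le C$.
Dyadic summation, using (c), (e), \eqref{e:comp}, and \eqref{e:count}, shows that for all $x\in\Omega_\lambda$
\begin{equation}\label{e:sums}
\int_M\frac{d\mu(q)}{W(x,q)^{2n}}\le C,\qquad
\sum_{p\in\cN}\frac{w_p}{W(x,p)^{2n}}\le C,\qquad
\sum_{p\in\cN}\frac{1}{W(x,p)^{2n}}\le Cr^{-2n}.
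\end{equation}
All sums and integrals below converge absolutely, with uniform bounds, by \eqref{e:sums}.
By Montel's theorem they inherit holomorphic dependence on the variables.

For $j=0$ and $j=m$ define
$$K^j_p(x,y)=\varphi_p(x)\overline{\varphi_p(y)}\,\big(1+\langle u_p(x),u_p(y)\rangle\big)^j,$$
$$I_j=\int_MK^j_q\,d\mu(q),\qquad S_j=\sum_{p\in\cN}w_pK^j_p .$$

\begin{lemma}\label{l:riemann}
On $M$ the function $I_j(x,x)$ is a constant $c_j$, and $1/C\le c_j\le C$. On $\Omega_\lambda\times\Omega_\lambda$ we have $|S_j-I_j|\le Cr$.
\end{lemma}

\begin{proof}
The function $I_j$ is ${\bf U}_\kappa$-invariant, so $I_j(x,x)$ is constant on $M$. The bounds on $c_j$ follow from (a), (e), and \eqref{e:sums}.

Let $q\in Q_p$. By (b) and (d), $\lambda|[x,q]-[x,p]|\le4rW(x,p)$, and $W(x,q)$ is comparable to $W(x,p)$.
Thus $|\varphi_q(x)-\varphi_p(x)|\le CrW(x,p)^{-A}$. By \eqref{e:uu}, replacing $p$ by $q$ changes
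$\langle u_p(x),u_p(y)\rangle$ by at most $CrW(x,p)W(y,p)$. Therefore
$$|K_q^j(x,y)-K_p^j(x,y)|\le Cr\big(W(x,p)W(y,p)\big)^{m-A}.$$
Integrate over $Q_p$, sum over $p$, and use \eqref{e:sums}.
\end{proof}

Errors will be measured after polarization. Put $\Delta_\lambda=\bigcup_{p\in M}P_\lambda(p)\times P_\lambda(p)$.
These sets, like the $\Omega_\lambda$, decrease as $\lambda$ increases.

\begin{definition}
A {\bf kernel of scale $\lambda$} is a bounded function $E$ on $\Delta_\lambda$, holomorphic in $(x,\overline y)$, such that
$E(y,x)=\overline{E(x,y)}$ and $E(\gamma x,\gamma y)=E(x,y)$ for $\gamma\in\Gamma$.
\end{definition}

Let $J_pF$ be the Taylor polynomial of degree $m$ of a holomorphic map $F$ at $p$.
Let $J_pE$ be the Taylor polynomial of total degree $m$, in $(x,\overline y)$, of a kernel $E$ at $(p,p)$.
In the next lemma $W$ and $u_p$ refer to the scale $\lambda$.

\begin{lemma}\label{l:taylor}
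Let $1\le L\le\lambda$ and $p\in M$. If $F:\Omega_{\lambda/L}\to\C^N$ is holomorphic and $\|F\|\le\beta$, then on $\Omega_\lambda$
$$\|F(x)-J_pF(x)\|\le C\beta L^{-(m+1)/2}W(x,p)^{m+1}.$$
If $E$ is a kernel of scale $\lambda/L$ and $|E|\le\beta$, then on $\Delta_\lambda$
$$|E(x,y)-J_pE(x,y)|\le C\beta L^{-(m+1)/2}\big(W(x,p)W(y,p)\big)^{m+1}.$$
The coefficients of $J_pE$, as a polynomial in $u_p(x)$ and $\overline{u_p(y)}$, form a Hermitian matrix with entries at most $C\beta$ in modulus.
\end{lemma}

\begin{proof}
Let $v$ be the coordinates centered at $p$ for the scale $\lambda/L$. They are the coordinates $u_p$ multiplied by $L^{-1}$ or $L^{-1/2}$,
so $\|v(x)\|\le2L^{-1/2}W(x,p)$. The Cauchy estimates on $\|v\|<\frac1{10}$ bound the coefficients of $J_pF$ in $v$ by $C\beta$.
They also bound the remainder by $C\beta\|v\|^{m+1}$ when $\|v\|\le\frac1{20}$.
When $\|v\|>\frac1{20}$, this bound holds for $F$ and $J_pF$ separately.
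The constants do not depend on $N$, since we may argue with $\langle F,e\rangle$ for unit vectors $e$.
The proof for $E$ is the same, using the variables $(v(x),\overline{v(y)})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:constr}]
Define $\nu$ and $m$ by
$$\nu=2n(2s+2)+1,\qquad \frac{m+1}2=2\nu+3s+2 .$$
The constants $C$ now depend only on $n$ and $s$. We take $\Lambda\ge2$ large compared with finitely many of them, and put
$$r=\Lambda^{-2s-2},\qquad R=r^{-4n-1},\qquad \delta_k=\Lambda^{-2sk}.$$
Note that $r^{-2n}=\Lambda^{\nu-1}$. Let $D=\binom{n+m}{m}$, let $N_1$ be an integer exceeding the bound in \eqref{e:count} for $t=R$,
and put $N=D(N_1+2)$. Choose $\lambda_0$ so that \eqref{e:free} holds for all $\lambda\ge\lambda_0$.

We construct the $g_k$ inductively, together with kernels $E_k$ of scale $\lambda_k$. With $h_k=g_1+\dots+g_k$, we require
\begin{gather}
\|g_i\|\le\Lambda^\nu\delta_{i-1}^{1/2}\ \text{ on }\Omega_{\lambda_i}\qquad(1\le i\le k),\label{e:ind1}\\
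1-|b(x)|^2-\|h_k(x)\|^2=\delta_k+E_k(x,x)\ \text{ on }M,\qquad |E_k|\le\delta_k/\Lambda\ \text{ on }\Delta_{\lambda_k}.\label{e:ind2}
\end{gather}
Start with $h_0=0$ and $E_0(x,y)=-b(x)\overline{b(y)}$. Suppose that stage $k$ is complete.
Write $\delta=\delta_k$ and $\delta'=\delta_{k+1}\le\delta/2$, and use the preceding notation at the scale $\lambda=\lambda_{k+1}$.

\medskip

{\it Step 1: local squared norms.} For $p\in\cN$ put
$$H_p(x,y)=\frac{\delta-\delta'}{c_m}\big(1+\langle u_p(x),u_p(y)\rangle\big)^m+\frac1{c_0}J_pE_k(x,y).$$
Regard $H_p$ as a Hermitian form in the $D$ monomials $u_p^\alpha$ with $|\alpha|\le m$.
The matrix of the first term is diagonal, with entries between $\delta/C$ and $C\delta$.
By Lemma \ref{l:taylor}, that of the second has norm at most $C\delta/\Lambda$.
For large $\Lambda$ the sum is positive definite. Hence there is a polynomial map $G_p$, with values in $\C^D$, such that
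\begin{equation}\label{e:G}
\langle G_p(x),G_p(y)\rangle=H_p(x,y),\qquad \|G_p(x)\|\le C\delta^{1/2}W(x,p)^m\ \text{ on }\Omega_\lambda .
\end{equation}

\medskip

{\it Step 2: orthogonality.} Treat the representatives $p_1,p_2,\dots$ in order.
Choose a $D$-dimensional subspace $V_{p_j}\subseteq\C^N$ orthogonal to the coefficients of $J_{p_j}h_k$,
and orthogonal to $V_q$ for each $q$ in an earlier orbit with $W(p_j,q)\le R$.
These requirements involve a subspace of dimension at most $D(N_1+1)$, so the choice is possible.
Compose $G_{p_j}$ with an isometry of $\C^D$ onto $V_{p_j}$.
For $\gamma\in\Gamma$ put $V_{\gamma p_j}=V_{p_j}$ and $G_{\gamma p_j}=G_{p_j}\circ\gamma^{-1}$.

Since $h_k$ and $E_k$ are $\Gamma$-invariant, \eqref{e:G} still holds for all $p\in\cN$, and
\begin{equation}\label{e:orth1}
\langle G_p(x),J_ph_k(y)\rangle=0 .
\end{equation}
By \eqref{e:free}, distinct points $p,q\in\cN$ with $W(p,q)\le R$ lie in different orbits. Hence
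\begin{equation}\label{e:orth2}
\langle G_p(x),G_q(y)\rangle=0\quad\text{if }p\ne q\text{ and }W(p,q)\le R .
\end{equation}
Define
$$g_{k+1}=g=\sum_{p\in\cN}\sqrt{w_p}\,\varphi_p\,G_p .$$
This map is $\Gamma$-invariant. By \eqref{e:sums} and \eqref{e:G}, on $\Omega_\lambda$ we have
$\|g\|\le Cr^{-2n}\delta^{1/2}\le\Lambda^\nu\delta^{1/2}$. Thus \eqref{e:ind1} holds at stage $k+1$.
If $\kappa=-1$ and $o\in M$, then $W(to,p)\to\infty$ as $t\to+\infty$, for each $p$.
Lemma \ref{l:geom}(c) and dominated convergence then give $g(to)\to0$.

\medskip

{\it Step 3: the new error.} Define four kernels of scale $\lambda$ by
\begin{align*}
Z_1&=\frac{\delta-\delta'}{c_m}(S_m-I_m)+\frac{E_k}{c_0}(S_0-I_0),\\
Z_2&=\frac1{c_0}\sum_pw_pK_p^0\,(J_pE_k-E_k),\\
Z_3&=\sum_{W(p,q)>R}\sqrt{w_pw_q}\,\varphi_p(x)\overline{\varphi_q(y)}\,\langle G_p(x),G_q(y)\rangle,\\
Z_4&=\langle g(x),h_k(y)\rangle+\langle h_k(x),g(y)\rangle .
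\end{align*}
By \eqref{e:G} and \eqref{e:orth2},
$$\langle g(x),g(y)\rangle=\sum_pw_pK_p^0H_p+Z_3=\frac{\delta-\delta'}{c_m}I_m+\frac{E_k}{c_0}I_0+Z_1+Z_2+Z_3 .$$
For $x=y\in M$ the first two terms on the right add up to $\delta-\delta'+E_k(x,x)$.
Hence the identity in \eqref{e:ind2} holds at stage $k+1$ with
$$E_{k+1}=-(Z_1+Z_2+Z_3+Z_4).$$

We claim that $|Z_i|\le C\delta r$ on $\Delta_\lambda$ for each $i$.
For $Z_1$ the claim follows from Lemma \ref{l:riemann}.
Lemma \ref{l:taylor} with $L=\Lambda$, together with \eqref{e:sums}, gives $|Z_2|\le C\delta\Lambda^{-(m+1)/2}\le C\delta r$.

For the other two, let $x,y\in P_\lambda(o)$. By \eqref{e:comp}, both $W(x,p)$ and $W(y,p)$ are comparable to $W(o,p)$.
In $Z_3$ we have $R<W(p,q)\le5W(o,p)W(o,q)$. Since $A-m\ge2n+1$,
$$|Z_3|\le\frac{C\delta}{R}\Big(\sum_pW(o,p)^{-2n}\Big)^2\le\frac{C\delta r^{-4n}}{R}=C\delta r .$$
For $Z_4$, apply Lemma \ref{l:taylor} to $g_{k+1-j}$ with $L=\Lambda^j$, for $1\le j\le k$.
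By \eqref{e:ind1} this map is bounded by $\Lambda^{\nu+sj}\delta^{1/2}$. Therefore
\begin{align*}
\|h_k(y)-J_ph_k(y)\|&\le C\Lambda^\nu\delta^{1/2}W(o,p)^{m+1}\sum_{j\ge1}\Lambda^{-j(2\nu+2s+2)}\\
&\le C\Lambda^{-\nu}r\,\delta^{1/2}W(o,p)^{m+1}.
\end{align*}
By \eqref{e:orth1} we may subtract $J_ph_k$ from $h_k$ in the term of $\langle g(x),h_k(y)\rangle$ indexed by $p$.
Since $2m+1-A=-2n$, we obtain
$$|\langle g(x),h_k(y)\rangle|\le C\Lambda^{-\nu}r\delta\sum_pW(o,p)^{-2n}\le C\Lambda^{-\nu}r^{-2n}\,r\delta\le C\delta r .$$
The other half of $Z_4$ is handled by symmetry, and the claim is proved.

It follows that $|E_{k+1}|\le C\delta r=C\delta'\Lambda^{-2}\le\delta'/\Lambda$ for large $\Lambda$.
None of the conditions imposed on $\Lambda$ depends on $k$, $\Gamma$, or $b$, so the induction is complete.
Now \eqref{e:ind1} gives the stated bound with $C_0=\Lambda^{\nu+s}$, and letting $k\to\infty$ in \eqref{e:ind2} gives the stated identity.
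\end{proof}

\section{Non-rational proper maps}

In both proofs we apply Theorem \ref{t:constr} with $s=\ell+1$ and put $h=\sum_kg_k$.
Constants may now depend on all of the data, but not on $k$ or on the point $z$.

\begin{proof}[Proof of Theorem \ref{t:smooth}]
Take $\kappa=1$, let $\Gamma$ be trivial, and let $b(z)=\epsilon e^{z_1}$ with $\epsilon>0$ small.
The set $\Omega_{\lambda_k}$ contains the ball of radius $1+\frac1{10\lambda_k}$.
By the Cauchy estimates, the derivatives of $g_k$ of order $j$ are at most $C\Lambda^{(j-s)k}$ on $\overline{\B^n}$.
These bounds are summable for $j\le\ell$, so $h\in C^\ell(\overline{\B^n})$.
The non-constant map $f=b\oplus h$ sends the sphere to the sphere. By the maximum principle it is a proper map between balls.
Its first component is not rational.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:discrete}]
Take $\kappa=-1$ and $b=0$. Write $z=(z',z_n)$, and for $z_n\ne0$ put $x=(1,z')/z_n$. Then
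$$[x,x]=\frac{1-\|z'\|^2}{|z_n|^2},$$
so $M$ corresponds to $\partial\B^n\setminus\partial\Sigma$. In homogeneous coordinates $(1:z':z_n)=(x:1)$.
The action $(x:1)\mapsto(Tx:1)$ identifies ${\bf U}_{-1}$ with the group of automorphisms of $\B^n$ preserving $\Sigma$.

Let $\Gamma_0\subseteq\Gamma$ be the subgroup in the definition of admissibility.
For $p,q\in M$, the number $|[p,q]|$ is the hyperbolic cosine of the distance between the points $p''/p_1$ and $q''/q_1$ of $\B^{n-1}\cong\Sigma$.
Hence $\Gamma_0$ is uniformly free, and we apply Theorem \ref{t:constr} to it. In particular $\Gamma$ is discrete.
Let $\Gamma_0\gamma_1,\dots,\Gamma_0\gamma_d$ be the cosets of $\Gamma_0$ in $\Gamma$, and replace each $g_k$ by
$d^{-1/2}\bigoplus_jg_k\circ\gamma_j$. The bounds, the decay at infinity, and the identity $\|h\|=1$ on $M$ are unchanged.
For each $\gamma\in\Gamma$ we now have $h\circ\gamma=\rho(\gamma)h$, where $\rho(\gamma)$ is a permutation matrix.

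In the coordinates $z$, the set $\Omega_{\lambda_k}$ is the complement of $\{z_n=0\}$ in the ellipsoid
$$\|z'\|^2+\Big(1-\frac1{4\lambda_k}\Big)|z_n|^2<1 .$$
Being bounded, $g_k$ extends holomorphically to this ellipsoid. Its decay at infinity says that the extension vanishes on $\Sigma$.
Let $z\in\overline{\B^n}\setminus\partial\Sigma$ and put $\tau=1-\|z'\|^2$. Then $\tau>0$ and $|z_n|^2\le\tau$.
At $z$ the two sides of the inequality defining the ellipsoid differ by at least $\tau/(4\lambda_k)$.
The ellipsoid therefore contains the ball of radius $\tau/(16\lambda_k)$ about $z$.
By the Cauchy estimates, $h$ is of class $C^\ell$ on $\overline{\B^n}\setminus\partial\Sigma$, and
\begin{equation}\label{e:dh}
\|h(z)\|\le C,\qquad\|dh_z\|\le C/\tau .
\end{equation}

Now apply the tensor product operation of [D] to the last coordinate of the identity map:
$$f(z)=z'\oplus z_nh(z).$$
By \eqref{e:dh},
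$$\|df_z\|\le C\Big(1+\frac{|z_n|}{\tau}\Big)\le C\tau^{-1/2}\le C(1-\|z\|^2)^{-1/2}.$$
The Hardy--Littlewood lemma shows that $f$ is H\"older continuous with exponent $\frac12$ on $\overline{\B^n}$.
Since $\|h\|=1$ on $M$, we have $\|f\|=1$ on the sphere, and so $f$ is a proper map between balls.

In homogeneous coordinates $f$ is $(x:1)\mapsto(x:h(x))$.
For $\gamma\in\Gamma$ we thus have $f\circ\gamma=\psi\circ f$, where $\psi$ is the target automorphism with matrix $\gamma\oplus\rho(\gamma)$.
Hence $\Gamma\subseteq\Gamma_f$, and $\Gamma_f$ is noncompact.
Because $h(0)=0$, the derivative $\partial f/\partial z_n$ vanishes at $0$. So $f$ is not an immersion, and is not totally geodesic.
By Theorem \ref{t:DX} it is not rational, and by Theorem \ref{t:main} the group $\Gamma_f$ is discrete.
\end{proof}

We end with Siu's problem [S], which [DX2] formulates as follows: for $n\ge2$, is a proper map totally geodesic whenever $\Gamma_f$
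contains a cocompact lattice of $\Aut(\B^n)$? See Cao and Mok [CM] for immersions with $N\le2n-1$.
Theorem \ref{t:holder} gives a positive answer when the modulus of continuity is $o(\sqrt t)$.
Theorem \ref{t:discrete} shows that a group acting cocompactly on a hyperplane section does not suffice.
Admissible groups are not Zariski dense, however, and our results do not settle the problem in general.

\section{Bibliography}

\medskip

[BM] S. Bochner and W. Martin, Several Complex Variables, Princeton University Press, Princeton, 1948.

\medskip

[CM] H. Cao and N. Mok, Holomorphic immersions between compact hyperbolic space forms, {\it Invent. Math.} 100 (1990), 49--61.

\medskip

[CD] D. Catlin and J. P. D'Angelo, A stabilization theorem for Hermitian forms and applications to holomorphic mappings,
{\it Math. Res. Lett.} 3 (1996), 149--166.

\medskip

[D] J. P. D'Angelo, Several Complex Variables and the Geometry of Real Hypersurfaces, CRC Press, Boca Raton, 1992.

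\medskip

[DX1] J. P. D'Angelo and M. Xiao, Symmetries in CR complexity theory, {\it Adv. Math.} 313 (2017), 590--627.

\medskip

[DX2] J. P. D'Angelo and M. Xiao, Symmetries and regularity for holomorphic maps between balls, arXiv:1711.06539.

\medskip

[Do] A. Dor, Proper holomorphic maps between balls in one co-dimension, {\it Ark. Mat.} 28 (1990), 49--100.

\medskip

[F1] F. Forstneri\v c, Extending proper holomorphic mappings of positive codimension, {\it Invent. Math.} 95 (1989), 31--62.

\medskip

[F2] F. Forstneri\v c, Embedding strictly pseudoconvex domains into balls, {\it Trans. Amer. Math. Soc.} 295 (1986), 347--368.

\medskip

[GWZ] E. Gevorgyan, H. Wang, and A. Zimmer, A rigidity result for proper holomorphic maps between balls, arXiv:2305.18590.

\medskip

[GL] D. Grundmeier and J. Lebl, Rational maps of balls and their associated groups, arXiv:2402.03152.

\medskip

[He] P. Heinzner, Geometric invariant theory on Stein spaces, {\it Math. Ann.} 289 (1991), 631--662.

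\medskip

[HPSSWZ] K. Huang, J. Park, A. Skenderi, J. A. Srimurthy, R. Wen, and A. Zimmer,
Rigidity of proper holomorphic maps between balls with H\"older boundary regularity, arXiv:2602.05795.

\medskip

[Hu] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions,
{\it J. Diff. Geom.} 51 (1999), 13--33.

\medskip

[K] A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, {\it Ark. Mat.} 16 (1978), 29--50.

\medskip

[Lw] E. L\o w, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls,
{\it Math. Z.} 190 (1985), 401--410.

\medskip

[Na] J. Nash, $C^1$ isometric imbeddings, {\it Ann. of Math.} 60 (1954), 383--396.

\medskip

[S] Y.-T. Siu, Some recent results in complex manifold theory related to vanishing theorems for the semipositive case,
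Arbeitstagung Bonn 1984, Lecture Notes in Math. 1111, Springer, 1985, 169--192.

\medskip

[St] B. Stens\o nes, Proper maps which are Lipschitz $\alpha$ up to the boundary, {\it J. Geom. Anal.} 6 (1996), 317--339.

\end{document}
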